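\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\II}{\mathrm{II}}
\newcommand{\one}{\mathbf 1_\Lambda}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\EPW}{\mathcal M^{\rm EPW}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Alb}{Alb}

\begin{document}

\title[Double EPW sextics and theta constants]{Double EPW sextics, equivariant analytic torsion, and theta constants of Gushel--Mukai threefolds: a structure theorem in dimension four}
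\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the equivariant analytic torsion invariant of double EPW sextics, a locally complete family of hyperk\"ahler fourfolds. A power of it is the Petersson norm of the product of an explicit Borcherds lift and Igusa's modular form of degree $10$, evaluated on the intermediate Jacobian of a Gushel--Mukai threefold. The main step is a Thomae formula for these intermediate Jacobians. It shows that an even theta constant vanishes exactly on the Noether--Lefschetz divisor of discriminant $20$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The subject of this paper is a four-dimensional counterpart of Yoshikawa's structure theorem for the analytic torsion of $K3$ surfaces with involution. We begin with that theorem.

Consider a $K3$ surface with an anti-symplectic involution. Let $M$ be its invariant lattice, $r$ the rank of $M$, and $g$ the total genus of the fixed curve. Yoshikawa \cite{Y04} used equivariant analytic torsion to define an invariant $\tau_M$ of the pair. For $r>10$ he proved in \cite{Y13} that
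\begin{equation}\label{eq:Y}
\tau_M^{-2^{g+1}(2^g+1)}=C_M\,\|\Psi_{M^\perp}(\cdot,F_{M^\perp})\|^{2^g}\,\|\chi_g\|^{16}.
\end{equation}
Here $\|\cdot\|$ is the Petersson norm and $\chi_g$ is the product of the even theta constants of the fixed curve. For a $2$-elementary lattice $L$ of signature $(2,n)$, the vector-valued form $F_L$ is induced from the form $\eta_{1^{-8}2^84^{-8}}\theta_{\mathbb A_1^+}^{10-n}$ of level $4$, and $\Psi_L(\cdot,F_L)$ is its Borcherds lift. Ma and Yoshikawa \cite{MY} later determined $\tau_M$ for all $75$ types.

Imaike \cite{Im1,Im2} constructed a similar invariant $\tau(Y,\iota)$ for hyperk\"ahler fourfolds $Y$ of $K3^{[2]}$-type with an anti-symplectic involution $\iota$. For many involutions induced from $K3$ surfaces he showed that it is a constant multiple of $\tau_M^{18-2r}$. The largest family of pairs $(Y,\iota)$ is not induced in this way. It has $20$ moduli, its invariant lattice is $\langle2\rangle$, and its general member is a double EPW sextic of O'Grady. Its anti-invariant lattice
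$$
\Lambda=\mathbb U^{\oplus2}\oplus\mathbb E_8^{\oplus2}\oplus\mathbb A_1^{\oplus2}
$$
does not embed in the $K3$ lattice. The fixed locus is a regular surface, so there is no fixed curve on which to evaluate a Siegel modular form.

A substitute comes from Fano geometry. An EPW sextic determines a family of Gushel--Mukai threefolds, that is, prime Fano threefolds of degree $10$. By Debarre and Kuznetsov \cite{DK4}, they all have the same intermediate Jacobian $J(Y)$, a principally polarized abelian variety of dimension $10$. Our first result says that $\tau^{1/18}$ satisfies \eqref{eq:Y} with the formal values $r=0$, $g=10$.

\begin{theorem}\label{thm:A}
There is a constant $C>0$ such that, for every smooth double EPW sextic $Y$ with covering involution $\iota$ and period $\varpi(Y)$,
$$
\tau(Y,\iota)^{-2^{10}(2^{10}+1)/9}
=C\,\|\Psi_\Lambda(\varpi(Y),2^9F_\Lambda)\|^{2}\,\|\chi_{10}(J(Y))\|^{16}.
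$$
\end{theorem}

Theorem \ref{thm:A} rests on a formula for each theta constant separately. Let $X$ be a smooth quadric section of a smooth fourfold $G={\rm Gr}(2,5)\cap\PP^7$, and let $W_X\to G$ be the double cover branched along $X$. A marking of the vanishing cohomology of $W_X$ gives a point $p$ of the period domain of $\Lambda$. We show that it also gives a level $2$ structure on $J(X)$. The $524800$ even theta characteristics of $J(X)$ are then labelled by a set $\cK$ attached to $\Lambda$. Each $\kappa\in\cK$ defines a sublattice $\Lambda_\kappa\subset\Lambda$ of index $2$, which embeds in $\II_{2,26}$ with orthogonal complement $\mathbb A_3^{\oplus2}$. Let $\Psi_\kappa$ be the corresponding quasi-pullback of Borcherds' form $\Phi_{12}$. It has weight $24$.

\begin{theorem}[Thomae formula]\label{thm:B}
There are roots of unity $\varepsilon_\kappa$, independent of $X$ and of the marking, such that
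$$
\bigl(\theta_\kappa(J(X))^4\bigr)_{\kappa\in\cK}=\bigl(\varepsilon_\kappa\Psi_\kappa(p)\bigr)_{\kappa\in\cK}\qquad\text{in }\PP^{524799}.
$$
\end{theorem}

Thus explicit infinite products compute the theta constants of $H^3(X)$ from the Hodge structure on $H^4(W_X)$. Their zeros give the following criterion.

\begin{theorem}\label{thm:C}
The intermediate Jacobian of a smooth Gushel--Mukai threefold or fivefold has a vanishing even theta constant if and only if the period of its EPW sextic lies on the Noether--Lefschetz divisor of discriminant $20$. A general pencil of quadric sections of $G$ has $594432$ such members, counted with multiplicity.
\end{theorem}

In \cite{Y13,MY}, the zeros of $\chi_g$ are located by studying effective theta characteristics on curves. This uses Riemann's singularity theorem, which is not available for $J(X)$. We use a degree argument instead. After division by a form that depends only on the Hodge bundle, $\theta_\kappa^8$ becomes a meromorphic automorphic form of weight $6$. If it did not vanish on the expected Heegner divisor, its restriction there would have a divisor of degree greater than $6$. The degrees are coefficients of an Eisenstein series by Kudla \cite{Ku} and Bruinier--K\"uhn \cite{BKn}. Barros, Flapan and Zuffetti \cite{BFZ} use estimates of the same kind to prove that certain Heegner divisors are extremal.

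Sect.\,\ref{s:lat} collects facts about $\Lambda$. Sect.\,\ref{s:GM} treats the period maps and constructs the level $2$ structure. Sect.\,\ref{s:Bor} describes the Borcherds products. In Sect.\,\ref{s:Hodge} we estimate the class of the Hodge bundle. Theorems \ref{thm:B} and \ref{thm:C} are proved in Sect.\,\ref{s:theta}. Theorem \ref{thm:A} is proved in Sect.\,\ref{s:tau}, the only place where \cite{Im1,Im2} are used. The Appendix contains the degree estimate.

\section{Lattices}\label{s:lat}

\subsection{Heegner divisors}
Root lattices are negative-definite. Write
$$
\Lambda=\II\oplus\Z e\oplus\Z f,\qquad \II=\mathbb U^{\oplus2}\oplus\mathbb E_8^{\oplus2},\qquad e^2=f^2=-2.
$$
The non-zero classes of $\Lambda^\vee/\Lambda$ are represented by $e/2$, $f/2$ and $\one=(e+f)/2$. Let $\Omega$ be a component of the period domain of $\Lambda$. Let $\Gamma\subset O^+(\Lambda)$ be the subgroup acting trivially on $\Lambda^\vee/\Lambda$, and set $\cM=\Omega/\Gamma$. We denote by $\cL$ the line bundle of automorphic forms of weight $1$, and by $\omega$ its Chern form for the Petersson metric.

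For $x^2<0$, let $H_x=x^\perp\subset\Omega$. For a set $S=-S$ of such vectors, put $H(S)=\sum_{x\in S/\pm1}H_x$. Let $\Delta$ be the set of roots of $\Lambda$, let $\Delta''=\Delta\cap2\Lambda^\vee$, and let $\Delta'=\Delta\setminus\Delta''$. We define
\begin{gather*}
\cD'=H(\Delta'),\qquad \cD''=H(\Delta'')=\cD_e+\cD_f,\qquad \cD=\cD'+\cD'',\\
\cH(n)=H(\{\lambda\in\one+\Lambda;\ \lambda^2=-n\})\quad(n=1,5),\\
\cE=H(\{x\in e/2+\Lambda;\ x^2=-5/2\}).
\end{gather*}
The summands $\cD_e$, $\cD_f$ correspond to the class of $d/2$, $d\in\Delta''$. In the numbering of \cite{DIM}, the divisors $\cD''$, $\cH(1)$, $\cD'$, $\cH(5)$ are those of discriminant $2$, $4$, $8$, $20$, and $\cE$ is one of the two components of discriminant $10$.

Invariant divisors and equivariant line bundles on $\Omega$ are regarded as classes in ${\rm Pic}(\cM)_\Q$. Multiplicities are always measured on $\Omega$.

\subsection{Quadratic forms modulo $2$}
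The space $V=\Lambda/2\Lambda^\vee=\II/2\II$ is a symplectic space of dimension $20$ over $\F_2$. Let $\cK$ be the set of quadratic forms on $V$ that refine the symplectic form and are even, i.e., have Arf invariant $0$. It has
$$
N=2^9(2^{10}+1)
$$
elements. For each non-zero $x\in V$, exactly $2^{18}$ of them take the value $1$ at $x$. For $\lambda\in\one+\Lambda$ and $x\in\Lambda$, set
$$
\kappa_\lambda(x)=x^2/2+\langle x,\lambda\rangle \bmod 2 .
$$

\begin{lemma}\label{lem:lat}
\begin{itemize}
\item[(1)] The map $\lambda\mapsto\kappa_\lambda$ identifies $(\one+\Lambda)/2\Lambda^\vee$ with the set of all quadratic refinements on $V$. The form $\kappa_\lambda$ is even if and only if $\lambda^2\equiv-1\bmod 4$.
\item[(2)] $\Gamma$ acts transitively on $\Delta'$, on $\{\lambda\in\one+\Lambda;\ \lambda^2=-n\}$ for $n=1,5$, and on $\cK$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Write $\lambda=v+(\alpha e+\beta f)/2$ with $v\in\II$ and $\alpha,\beta$ odd. Then $\kappa_\lambda(e)=\kappa_\lambda(f)=0$, and $\kappa_\lambda(x)=x^2/2+\langle x,v\rangle$ on $\II$. The form $x^2/2$ on $\II/2\II$ is even, so $\kappa_\lambda$ has Arf invariant $v^2/2$. Finally, $\lambda^2\equiv v^2-1\bmod4$.

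(2) The first two assertions follow from Eichler's criterion, since $2\lambda$ is primitive of divisibility $2$. Let $\kappa=\kappa_{v+\one}$ be even. We may take $v$ zero or primitive. In the second case, Eichler's criterion gives $v=u_1+mu_2$ for a standard basis $u_1,u_2$ of some hyperbolic plane in $\II$. As $m$ is even, we may replace $v$ by $u_1$. Hence every $\kappa\in\cK$ equals $\kappa_\mu$ for some $\mu$ with $\mu^2=-1$.
\end{proof}

For $\kappa\in\cK$ and $n=1,5$, we put
$$
\cD'_\kappa=H(\{d\in\Delta';\ \kappa(d)=1\}),\qquad
\cH_\kappa(n)=H(\{\lambda;\ \lambda^2=-n,\ \kappa_\lambda=\kappa\}).
$$
Then
\begin{equation}\label{eq:sum}
\sum_{\kappa\in\cK}\cD'_\kappa=2^{18}\cD',\qquad \sum_{\kappa\in\cK}\cH_\kappa(n)=\cH(n).
\end{equation}

\section{Gushel--Mukai threefolds and double EPW sextics}\label{s:GM}

\subsection{The period maps}
Let $V_6$ be a complex vector space of dimension $6$. In the Grassmannian of Lagrangian subspaces $A\subset\bigwedge^3V_6$, let $\Sigma$ be the prime divisor of those containing a non-zero decomposable vector. The quotient of the complement of $\Sigma$ by $PGL(V_6)$ is the moduli space $\EPW$ of EPW sextics.

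Set $P=|\cO_G(2)|\cong\PP^{30}$, and let $P^o\subset P$ be the set of smooth members. Its complement, the discriminant, is an irreducible hypersurface. For $X\in P^o$, the vanishing lattice in $H^4(W_X,\Z)$ is isometric to $\Lambda$ after a change of sign. The covering involution acts on it by $-1$, and hence trivially on $\Omega$ and $V$. Each smooth Gushel--Mukai variety $X$ of dimension at least $3$ has an associated Lagrangian $A(X)\notin\Sigma$.

\begin{proposition}\label{prop:known}
\begin{itemize}
\item[(1)] The morphism $P^o\to\EPW$, $X\mapsto A(X)$, is surjective with connected fibers.
\item[(2)] The period map of double EPW sextics embeds $\EPW$ in $\cM$ as an open subset disjoint from $\cD\cup\cH(1)$. It is regular at the general point of $\Sigma$ and maps $\Sigma$ dominantly to $\cD'/\Gamma$.
\item[(3)] The composite $\wp\colon P^o\to\cM$ is the period map of the fourfolds $W_X$.
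\item[(4)] There is a morphism $J\colon\EPW\to\cA_{10}$ with $J(A(X))=J(X)$ for every smooth Gushel--Mukai variety $X$ of dimension $3$ or $5$.
\item[(5)] Suppose that the double EPW sextic $(Y,h)$ of $A$ is smooth, and let $B=Y^\iota$. Then $J(A)\cong\Alb(\widetilde B)$, where $\widetilde B\to B$ is the \'etale double cover defined by $K_B\otimes h^{-3}$.
\end{itemize}
\end{proposition}

\begin{proof}
By \cite{DK1,DK3}, the threefolds in $P^o$ with Lagrangian $A$ are parametrized, up to isomorphism, by the irreducible surface of hyperplanes $V_5\subset V_6$ with $\dim(A\cap\bigwedge^3V_5)=2$. Isomorphisms between members of $P^o$ extend to $G$, and ${\rm Aut}(G)$ is connected \cite{PV}. This gives (1). See \cite{OG} for (2), \cite{DK2,DK3} for (3), and \cite{DK4} for (4) and (5).
\end{proof}

\begin{lemma}\label{lem:node}
The map $\wp$ extends to the general point of the discriminant and sends the discriminant dominantly to $\cD'/\Gamma$. Let $t$ be a local parameter of a general pencil at a nodal member, and let $d$ be the vanishing cycle of the fourfolds. Then a local equation of $H_d$ pulls back to $t^{1/2}$ times a unit.
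\end{lemma}

\begin{proof}
Let $A\in\Sigma$ be general. It contains exactly one decomposable line $\bigwedge^3U$. The hyperplanes $V_5$ with $\dim(A\cap\bigwedge^3V_5)\geq2$ form a set of dimension at least $2$. Among them, those containing $U$ form a sextic curve, and only finitely many have an intersection of dimension $\geq3$; apply \cite{OG} to $A^\perp$. So for some $V_5$, the space $A\cap\bigwedge^3V_5$ is two-dimensional and has no decomposable vectors. The linear section of ${\rm Gr}(2,V_5)$ that it defines is then smooth.

The correspondence of \cite{DK1} between $(A,V_5)$ and the equations of $X$ is given by linear algebra and applies to singular $X$. It produces a member of $P$ with Lagrangian $A$, which is singular because $A\in\Sigma$. The first assertion now follows from Proposition \ref{prop:known} (2).

The fourfold $W_X$ is a hypersurface $w^2=Q$ in the cone over $G$. The smooth locus of the cone has canonical bundle $\cO(-4)$. If $\xi$ generates $K(4)$, the residue of $\xi/(w^2-Q)^2$ lies in $H^{3,1}(W_X)$. Near the node the family is $x_1^2+\dots+x_5^2=t$. Hence all periods of this residue are bounded, and its period on $d$ is $t^{1/2}$ times a unit. The equation of $H_d$ therefore vanishes to order at most $1/2$ in $t$. The order is at least $1/2$, because the local monodromy is the reflection in $d$.
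\end{proof}

In particular, $\wp$ is regular outside a subset of codimension $2$ in $P$, and there its values avoid $\cD''\cup\cH(1)$. Since $\wp$ is dominant, we obtain:
\begin{equation}\label{eq:Koecher}
\text{a rational function on $\cM$ with poles only on $\cD''\cup\cH(1)$ is constant.}
\end{equation}

\begin{lemma}\label{lem:Pic}
The classes $\cD'$, $\cH(1)$, $\cD_e$, $\cD_f$ form a basis of ${\rm Pic}(\cM)_\Q$. These are the only divisors in $\cM\setminus\EPW$.
\end{lemma}

\begin{proof}
A unit on $\EPW$ pulls back to a unit on $P^o$, so it is constant. Hence the prime divisors in $\cM\setminus\EPW$ are linearly independent in ${\rm Pic}(\cM)_\Q$. It remains to see that this space has dimension at most $4$ (cf.\ \cite{LO}).

It is spanned by Heegner divisors \cite{BLMM}. By \cite{Bo99}, its dimension is at most that of the space of modular forms of weight $11$ for the Weil representation of $\langle2\rangle^{\oplus2}$. The modular forms for this representation form a free $\mathbf C[E_4,E_6]$-module with generators of weights $1,3,3,5$. Its part of weight $11$ has dimension $4$.
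\end{proof}

\subsection{The level $2$ structure}
Let $\cA_{10}(2)^*$ be the Satake compactification of the moduli space of principally polarized abelian tenfolds whose $2$-torsion is identified symplectically with $V$.

\begin{proposition}\label{prop:level}
On $P^o$, the symplectic local systems $H_3(X,\F_2)$ and $V$ are isomorphic, by a map that matches the vanishing cycles of $X$ and $W_X$. This isomorphism lifts $J$ to a $\Gamma$-equivariant meromorphic map $J\colon\Omega\dashrightarrow\cA_{10}(2)^*$, which is holomorphic outside codimension $2$.
\end{proposition}

\begin{proof}
Take a Lefschetz pencil through $X$. Join the base point to the critical values by disjoint paths with distinct initial directions. Let $T_1,\dots,T_m\subset G$ be the thimbles, with boundaries $\delta_i\subset X$ meeting transversally. The preimage of $T_i$ in $W_X$ is a $4$-sphere, namely the vanishing cycle $d_i$ of the corresponding pencil of fourfolds. For $i\ne j$, the spheres $d_i$ and $d_j$ meet transversally, exactly at the points of $\delta_i\cap\delta_j$. Hence
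$$
\langle d_i,d_j\rangle\equiv\langle\delta_i,\delta_j\rangle\bmod2 .
$$
This also holds for $i=j$. So the two maps from $\F_2^m$ to $H_3(X,\F_2)$ and to $V$ induce the same alternating form on $\F_2^m$.

The first map is onto, since $H_3(G,\Z)=0$. Thus the form has rank $20$, which forces the second map to be onto. Both kernels equal the radical, and we obtain an isomorphism sending $\delta_i$ to $d_i$. It commutes with the Picard--Lefschetz transformations, hence with $\pi_1(P^o)$.

Over a dense Zariski open subset of $\EPW$, the automorphism group of $J$ is $\{\pm1\}$, the group $\Gamma/\pm1$ acts freely, and $\wp$ is a topological fibration. Both local systems descend to this subset. The isomorphism descends too, because the fibers of $\wp$ are connected. This gives a rational map from a finite normal cover of $\cM$ to the projective variety $\cA_{10}(2)^*$.
\end{proof}

The even theta constants $\theta_\kappa$ are indexed by $\kappa\in\cK$. Their eighth powers have weight $4$, are permuted by $Sp_{20}(\Z)$, and have no common zero on $\cA_{10}(2)^*$ \cite{Ig}. We also write $\theta_\kappa^8$ for their pull-backs to $\Omega$. These are sections of $\cF^4$, where $\cF$ denotes the pull-back of the Hodge line bundle, extended across codimension $2$. None of them is identically zero, because $\Gamma$ is transitive on $\cK$. Let $\omega_{\cA}$ be the Chern form of the Hodge line bundle on $\cA_{10}$.

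\subsection{The fixed surface}
Let $S$ be a smooth quartic surface without lines. Beauville's involution on $S^{[2]}$ is a deformation of the covering involution of a double EPW sextic. Its period lies on $\cH(1)$, where it is identified with the period of $S$. Its fixed locus is the surface of bitangents of $S$ \cite{Fe,OG}. By Welters \cite{We}, this surface is regular and has an \'etale double cover whose Albanese variety is the intermediate Jacobian $J'(S)$ of the double solid branched along $S$. All the fixed surfaces $B$ in this family have Euler number $192$ \cite{Be11}. Hence $b_1(B)=0$ and $b_2(B)=190$.

Let $\sigma$ be the Chern form of $\det H^0(B,K_B)$ with its $L^2$-metric.

\begin{proposition}\label{prop:surface}
Near the period of $S^{[2]}$, the map $J$ is holomorphic with values in $\cA_{10}$. There, and on the locus of smooth double EPW sextics, $\sigma=9J^*\omega_\cA$. On the family of quartics without lines, $J^*\omega_\cA=J'^*\omega_\cA$.
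\end{proposition}

\begin{proof}
Over a small ball around the period of $S^{[2]}$, the surfaces $B$ and their covers $\widetilde B$ form smooth families. The very general $J(X)$ has Hodge group $Sp_{20}$ by \cite[Sect.\,4.4]{De}. Its principal polarization is therefore a multiple of the flat polarization induced by $h$. So $\Alb(\widetilde B)$ is a principally polarized family over the whole ball, and it extends $J$.

Since $b_1(B)=0$, the covering involution acts by $-1$ on $H^1(\widetilde B,\Q)$. The cup product gives a flat map
\begin{equation}\label{eq:cup}
\textstyle\bigwedge^2H^1(\widetilde B,\Q)\longrightarrow H^2(B,\Q)
\end{equation}
between spaces of dimension $190$. At a very general point, the source is the sum of the line of the polarization and an irreducible Hodge structure containing $\bigwedge^2H^{1,0}$. The map is non-zero on the line. If it vanished on the other summand, the Albanese image would be a curve, and $J(X)$ would be a Jacobian. This is false by \cite[Th.\,5.6]{Be77}. Hence \eqref{eq:cup} is an isomorphism.

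By Schur's lemma, the intersection form on the second summand is a constant multiple of the form induced by the polarization. Thus $H^{2,0}(B)\cong\bigwedge^2H^{1,0}(\widetilde B)$ is an isometry up to a constant factor. Taking determinants gives $\sigma=9J^*\omega_\cA$.

The very general $J'(S)$ also has Hodge group $Sp_{20}$, by the same argument with vanishing cycles, and it is not a Jacobian \cite{Vo}. The proof above, applied to Welters' cover, gives $\sigma=9J'^*\omega_\cA$ on the family of quartics.
\end{proof}

\section{Borcherds products}\label{s:Bor}

\subsection{Quasi-pullbacks of $\Phi_{12}$}
Let $L\subset\II_{2,26}$ be a primitive sublattice of signature $(2,20)$ with orthogonal complement $R$. By \cite{Bo95,BKPS}, the quasi-pullback of $\Phi_{12}$ is a holomorphic Borcherds product, of weight $12$ plus half the number of roots of $R$. Its divisor is $\frac12\sum H_x$, where the sum runs over the roots $(x,y)\in L^\vee\oplus R^\vee$ of $\II_{2,26}$ with $x^2<0$.

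Take first $L=\Lambda$ and $R=\mathbb D_6$, as in \cite{LO}. The lattice $\mathbb D_6$ has $60$ roots. Its three non-trivial cosets in $\mathbb D_6^\vee$ have $12$, $32$, $32$ minimal vectors, of norms $-1$, $-3/2$, $-3/2$. We obtain a form $\Psi_0$ of weight $42$ with
\begin{equation}\label{eq:Psi0}
\dv\Psi_0=\cD'+12\,\cH(1)+33\,\cD''.
\end{equation}

For $\kappa=\kappa_\lambda\in\cK$, set $\Lambda_\kappa=\{x\in\Lambda;\ \langle x,\lambda\rangle\in2\Z\}$. By Lemma \ref{lem:lat} (1), this lattice depends only on $\kappa$, and
$$
\Lambda_\kappa^\vee=\Lambda^\vee\sqcup\{\lambda'/2;\ \lambda'\in\one+\Lambda,\ \kappa_{\lambda'}=\kappa\}.
$$

\begin{proposition}\label{prop:Psi}
The lattice $\Lambda_\kappa$ embeds primitively in $\II_{2,26}$ with complement $\mathbb A_3^{\oplus2}$. The quasi-pullback $\Psi_\kappa$ has weight $24$, and
\begin{equation}\label{eq:Psik}
\dv\Psi_\kappa=\cD'_\kappa+4\,\cH_\kappa(5)+24\,\cH_\kappa(1)+6\,\cH(1)+16\,\cD''.
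\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:lat} (2), we may take $\lambda=\one$. Then $\Lambda_\kappa=\II\oplus\Z(e+f)\oplus\Z(e-f)$, with discriminant form $-(i^2+j^2)/4$ on $(\Z/4)^2$. The discriminant form of $\mathbb A_3^{\oplus2}$ is $-3(i^2+j^2)/4$. The bijection $(i,j)\mapsto(i+2j,2i+j)$ is an anti-isometry between them, and it defines the embedding.

The lattice $\mathbb A_3^{\oplus2}$ has $24$ roots. The vectors $y$ of its dual with $y^2>-2$ are listed below, together with the divisor formed by the matching vectors $x\in\Lambda_\kappa^\vee$.
$$
\begin{array}{c|ccccc}
y^2&0&-3/4&-1&-3/2&-7/4\\
\text{number in each coset}&1&4&6&16&24\\ \hline
x^2&-2&-5/4&-1&-1/2&-1/4\\
\text{divisor}&\cD'_\kappa&\cH_\kappa(5)&\cH(1)&\cD''&\cH_\kappa(1)
\end{array}
$$
This gives the weight and the divisor.
\end{proof}

We take the forms $\Psi_\kappa$ to be $\Gamma$-translates of one of them. The stabilizer of $\kappa$ preserves $\dv\Psi_\kappa$ and has finite abelianization. So these translates are well defined up to roots of unity.

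\subsection{The lift of $F_\Lambda$}
The construction of $F_\Lambda$ in \cite[Sect.\,7]{Y13} applies to every even $2$-elementary lattice. For our $\Lambda$, \cite[(7.9)]{Y13} gives the terms of non-positive order in $q$:
$$
\bigl(q^{-1}-12(2^{10}+1)\bigr)\mathbf e_0+2^{10}q^{-1/4}(\mathbf e_{e/2}+\mathbf e_{f/2})-2^{-6}\bigl(q^{-5/2}+6q^{-1/2}\bigr)\mathbf e_{\one}.
$$
The form $2^9F_\Lambda$ has integral coefficients. By \cite[Th.\,13.3]{Bo98}, its lift is a meromorphic automorphic form of weight $-6N$ with
\begin{equation}\label{eq:PsiF}
\dv\Psi_\Lambda(\cdot,2^9F_\Lambda)=2^9\,\cD'+N\,\cD''-8\,\cH(5)-48\,\cH(1).
\end{equation}

\section{The Hodge bundle on the period domain}\label{s:Hodge}

We test $\cF$ on four complete curves in $\cM$. Let $C_1$ be the period curve of a general pencil in $P$. For a component $H_\mu$ of $\cH(1)$, we have $\Lambda\cap\mu^\perp\cong\II\oplus\langle-4\rangle$. So a general pencil of quartic surfaces gives a curve $C_2$ in $\cH(1)/\Gamma$. Likewise, the double planes branched along a general pencil of sextics give curves $C_e$ in $\cD_e/\Gamma$ and $C_f$ in $\cD_f/\Gamma$.

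\begin{lemma}\label{lem:table}
The degrees on these curves are as follows. Those on $C_f$ are obtained by exchanging $e$ and $f$.
$$
\begin{array}{c|cccccc}
&\cL&\cD'&\cH(1)&\cD_e&\cD_f&\cF\\ \hline
C_1&3/2&63&0&0&0&18\\
C_2&1&54&-1&0&0&\geq15\\
C_e&1/2&75/2&0&-1/2&0&\geq0
\end{array}
$$
\end{lemma}

\begin{proof}
\textbf{The curve $C_1$.} The base locus of the pencil is a regular surface $Z$ of degree $20$ with $K_Z=\cO_Z(1)$. Thus $p_g(Z)=8$ and $\chi_{\rm top}(Z)=88$. Since $\chi_{\rm top}(G)=6$ and $\chi_{\rm top}(X)=-16$, there are $6+88+32=126$ nodal members. By Lemma \ref{lem:node}, $\cD'\cdot C_1=63$, and $C_1$ misses $\cD''\cup\cH(1)$. Then \eqref{eq:Psi0} gives $\cL\cdot C_1=3/2$.

The map $J$ is regular along $C_1$. So $\cF\cdot C_1=\deg E$, where $E$ is the canonical extension to $\PP^1$ of the rank $10$ bundle $H^{2,1}(X)$. Let $\mathbb V$ be the direct image on $\PP^1$ of the local system $H^3(X)$. By \cite{Zu}, $H^i(\PP^1,E^\vee)$ is the part of type $(1,2+i)$ of $H^i(\PP^1,\mathbb V)$. For $i=0$ it vanishes, since $H^3(G)=0$. For $i=1$ it is $H^{1,3}$ of the blow-up of $G$ along $Z$, which has dimension $p_g(Z)=8$. By Riemann--Roch, $10-\deg E=-8$.

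\textbf{The curves $C_2$ and $C_e$.} The degrees of $\cL$ are classical. Suppose that $H_x$ is a component of $\cD''\cup\cH(1)$, different from $H_\mu$, that meets $H_\mu$. We normalize $x^2$ to be $-1/2$ or $-1$. The projection of $x$ to $\mu^\perp$ then has norm $-1/4$ or $-1$. So the intersection parametrizes unigonal or hyperelliptic $K3$ surfaces of degree $4$. Similarly, the other components of $\cD''\cup\cH(1)$ meet $H_e$ only in the unigonal locus of degree $2$. Our pencils contain no such surfaces. Since $\cO(H_x)|_{H_x}=\cL^{-1}$, this gives the degrees of $\cH(1)$, $\cD_e$ and $\cD_f$. The degrees of $\cD'$ follow from \eqref{eq:Psi0}. They agree with the classical numbers $108$ and $75$ of nodal members.

Neither curve lies in the indeterminacy locus of $J$. Hence the degree of $\cF$ on each is at least the integral of $J^*\omega_\cA$, which is non-negative. For $C_2$, Proposition \ref{prop:surface} identifies this integral with the degree of the Hodge bundle of the double solids $w^2=f_0+tf_1$. The space $H^{2,1}$ of such a solid is spanned by the residues of ten forms with denominator $(w^2-f_0-tf_1)^2$ and quadratic numerators. Their periods grow at most logarithmically at the nodal members. Rescaling $w$ shows that each form is $O(t^{-3/2})$ as $t\to\infty$. Their exterior product therefore has no poles and vanishes to order $15$ at infinity.
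\end{proof}

\begin{proposition}\label{prop:Phi}
In ${\rm Pic}(\cM)_\Q$ we have
\begin{equation}\label{eq:class}
4\cF-6\cL=\cD'+b\,\cH(1)+\nu_e\cD_e+\nu_f\cD_f,\qquad b\leq0,\quad \nu_e,\nu_f\leq81 .
\end{equation}
\end{proposition}

\begin{proof}
Expand $4\cF-6\cL$ in the basis of Lemma \ref{lem:Pic}, and let $a$ be the coefficient of $\cD'$. The curve $C_1$ gives $63a=72-9$, so $a=1$. The curve $C_2$ gives $54-b\geq60-6$. The curve $C_e$ gives $(75-\nu_e)/2\geq-3$, and $C_f$ gives the same bound for $\nu_f$.
\end{proof}

Let $\Phi$ be a $\Gamma$-invariant meromorphic section of $\cF^4\otimes\cL^{-6}$ whose divisor is the right side of \eqref{eq:class}. Strictly speaking, only a power of $\Phi$ is defined. Identities involving $\Phi$ are understood after raising both sides to a sufficiently divisible power.

\section{Theta constants as automorphic forms}\label{s:theta}

\begin{lemma}\label{lem:boundary}
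For every $\kappa\in\cK$, we have $\dv\theta_\kappa^8\geq2\,\cD'_\kappa$.
\end{lemma}

\begin{proof}
Let $d\in\Delta'$ with $\kappa(d)=1$. By Lemmas \ref{lem:lat} and \ref{lem:node}, a general point of $H_d$ is the period of a nodal member of a general pencil. Let $t$ be the local parameter and $\delta$ the vanishing cycle of the threefolds. The class $\delta$ is primitive, since the vanishing cycles are conjugate and generate $H_3(X,\Z)$. In a symplectic basis beginning with $\delta$, the period matrix is
$$
\frac{\log t}{2\pi i}\,{\rm diag}(1,0,\dots,0)+(\text{holomorphic in }t).
$$
By Proposition \ref{prop:level}, $\kappa(\delta)=1$. This means that the first entry of the upper characteristic of $\theta_\kappa$ is $1/2$. The theta series then gives $\theta_\kappa^8=O(t)$, as in \cite[Lemma 4.1]{Y13}. By Lemma \ref{lem:node}, $\theta_\kappa^8$ vanishes to order at least $2$ along $H_d$.
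\end{proof}

\begin{proposition}\label{prop:key}
The section $\theta_\kappa^8$ vanishes to order at least $8$ along $\cH_\kappa(5)$.
\end{proposition}

\begin{proof}
Let $\lambda^2=-5$ and $\kappa_\lambda=\kappa$. The quotient $\theta_\kappa^8/\Phi$ is a meromorphic automorphic form of weight $6$. By Lemma \ref{lem:boundary} and Proposition \ref{prop:Phi},
$$
\dv(\theta_\kappa^8/\Phi)\geq2\,\cD'_\kappa-\cD'-81\,\cD''.
$$
Suppose that $\theta_\kappa^8$ does not vanish identically on $H_\lambda$. Then the quotient restricts to a non-zero meromorphic form of weight $6$ on $H_\lambda$, so its divisor there has degree $6$. By Proposition \ref{prop:degree} of the Appendix, the restriction of the right side already has degree greater than $6$. This is a contradiction.

It remains to bound the order. By Lemma \ref{lem:Pic}, a general point of $H_\lambda$ is the period of some $A\notin\Sigma$. It lies outside $\cE$, so the double EPW sextic of $A$ is smooth \cite{DM}. Since smooth double EPW sextics form a locally complete family, the Lagrangians near $A$ map submersively to $\Omega$. The hyperplanes $V_5$ with $\dim(A\cap\bigwedge^3V_5)=2$ form a smooth scheme of the expected dimension \cite{OG}. So we can choose such a $V_5$ holomorphically as $A$ varies. Near our point, $J$ is thus the period map of a smooth family of threefolds, and it lifts to the Siegel upper half-space. Hence $\theta_\kappa$ itself is locally holomorphic, and the order of $\theta_\kappa^8$ is divisible by $8$.
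\end{proof}

\begin{theorem}\label{thm:main}
We have $\dv\Phi=\cD$. After $\Phi$ is multiplied by a suitable constant, the following hold for all $\kappa\in\cK$, the first up to a root of unity:
\begin{gather}
\theta_\kappa^8=\Phi\,\Psi_\kappa^2/\Psi_0,\label{eq:Thomae}\\
\dv\theta_\kappa^8=2\,\cD'_\kappa+8\,\cH_\kappa(5)+48\,\cH_\kappa(1).\label{eq:divtheta}
\end{gather}
\end{theorem}

\begin{proof}
The non-zero form $R_\kappa=\theta_\kappa^8\Psi_0/(\Phi\Psi_\kappa^2)$ has weight $6+42-48=0$. By \eqref{eq:Psi0}, \eqref{eq:Psik} and \eqref{eq:class},
\begin{equation}\label{eq:R}
\begin{aligned}
\dv R_\kappa={}&\dv\theta_\kappa^8-2\,\cD'_\kappa-8\,\cH_\kappa(5)-48\,\cH_\kappa(1)\\
&-b\,\cH(1)-(\nu_e-1)\cD_e-(\nu_f-1)\cD_f .
\end{aligned}
\end{equation}
By Lemma \ref{lem:boundary} and Proposition \ref{prop:key}, its poles lie on $\cD''\cup\cH(1)$.

For a suitable $k$, the group $\Gamma$ permutes the functions $R_\kappa^k$ transitively. Their elementary symmetric functions are rational functions on $\cM$, and they are constant by \eqref{eq:Koecher}. So the $R_\kappa^k$ are constant and all equal. This proves \eqref{eq:Thomae}.

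Now the left side of \eqref{eq:R} is zero. Consider the minimum over $\kappa$ of the order of $\theta_\kappa^8$ along a component of $\cH(1)$, $\cD_e$ or $\cD_f$. By \eqref{eq:R}, it equals $b$, $\nu_e-1$ or $\nu_f-1$ respectively. These minima are zero, because the $\theta_\kappa^8$ have no common zero outside codimension $2$. The remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By \eqref{eq:Thomae}, the meromorphic functions $\theta_\kappa^4/\theta_{\kappa'}^4$ and $\Psi_\kappa/\Psi_{\kappa'}$ differ by a constant root of unity. The common factor $\Phi/\Psi_0$ has neither zeros nor poles over $\EPW$. So the equality holds at every $X\in P^o$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Summing \eqref{eq:divtheta} over $\kappa$ and using \eqref{eq:sum}, we get
\begin{equation}\label{eq:chi}
\dv J^*\chi_{10}^8=2^{19}\,\cD'+8\,\cH(5)+48\,\cH(1).
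\end{equation}
Of these three divisors, only $\cH(5)$ meets $\EPW$. With Proposition \ref{prop:known} (4), this proves the criterion. Since $\chi_{10}^8$ has weight $4N$, Lemma \ref{lem:table} gives
\[
\cH(5)\cdot C_1=(72N-63\cdot2^{19})/8=594432.\qedhere
\]
\end{proof}

\section{An explicit formula for $\tau$}\label{s:tau}

Let $(Y,\iota)$ be a fourfold of $K3^{[2]}$-type with an anti-symplectic involution whose invariant lattice is $\langle2\rangle$. With a suitable labelling of $e$ and $f$, the periods of such pairs fill $\cM^o=(\Omega\setminus(\cD\cup\cE))/\Gamma$ \cite{DM}. Equip $Y$ with an invariant Ricci-flat K\"ahler metric of volume $1$. Since $B=Y^\iota$ is regular, Imaike's invariant is
$$
\tau(Y,\iota)=\tau_\iota(\Omega^1_Y)\,\tau(\cO_B)^{-2}\,{\rm Vol}(B)^{-2}.
$$
The first factor is the equivariant analytic torsion of the cotangent bundle, and $\tau(\cO_B)$ is the analytic torsion of $B$. We use the following two results, specialized to the case where $\iota$ has trace $-19$ on $H^{1,1}(Y)$.

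\begin{theorem}[Imaike]\label{thm:Imaike}
The invariant $\tau$ is a smooth positive function on $\cM^o$.
\begin{itemize}
\item[(1)] It satisfies $-dd^c\log\tau=27\,\omega-2\,\sigma$.
\item[(2)] Take an irreducible algebraic curve in $\cM$ that meets $\cM^o$. If $s$ is a local parameter at a smooth point of the curve lying on $\cD\cup\cE$, then $\log\tau=a\log|s|^2+O(\log\log|s|^{-1})$ for some $a\in\Q$.
\end{itemize}
\end{theorem}

\begin{proof}
See \cite[Th.\,0.2]{Im1} and \cite[Th.\,0.1]{Im2}.
\end{proof}

\begin{theorem}\label{thm:tau}
There is a constant $C'>0$ with $\tau=C'\|\Phi\|^{-9}$.
\end{theorem}

\begin{proof}
Set $u=\log\tau+9\log\|\Phi\|$. By Lemma \ref{lem:Pic} and Proposition \ref{prop:surface}, the map $J$ takes values in $\cA_{10}$ outside a subset of codimension $2$ in $\cM^o$. Outside that subset, Theorem \ref{thm:main} gives
$$
-dd^c\log\|\Phi\|^2=4J^*\omega_\cA-6\,\omega .
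$$
Since $\sigma=9J^*\omega_\cA$, Theorem \ref{thm:Imaike} (1) shows that $dd^cu=0$. So $u$ extends to a pluriharmonic function on $\cM^o$.

Near a general point of a component $\{s=0\}$ of $\cM\setminus\cM^o$, write $u=\alpha\log|s|^2+{\rm Re}\,\varphi$. Here $\alpha$ is a real constant and $\varphi$ is holomorphic for $s\neq0$. Foliate the neighbourhood by pieces of algebraic curves transversal to $\{s=0\}$. On each of them, $u=O(\log|s|)$ by Theorem \ref{thm:Imaike} (2). Hence $\varphi$ extends holomorphically. It follows that $dd^cu$ is the current on $\Omega$ of a real divisor
$$
\alpha_1\cD'+\alpha_2\cE+\alpha_e\cD_e+\alpha_f\cD_f .
$$
As $u$ is $\Gamma$-invariant, this divisor has degree zero on every complete curve in $\cM$.

We compute $\cE\cdot C_2$. Let $H_x$ be a component of $\cE$ that meets $H_\mu$. Then $\langle x,\mu\rangle$ is $\pm1/2$ or $\pm3/2$, and the projection of $x$ to $\mu^\perp$ has norm $-9/4$ or $-1/4$. Thus $\cE|_{H_\mu}$ is the sum of the Noether--Lefschetz divisor of a line and the unigonal divisor. A general pencil of quartics meets the first in $320$ points \cite{MP} and misses the second. The curves $C_1$ and $C_2$ therefore give
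$$
63\,\alpha_1+(\cE\cdot C_1)\,\alpha_2=0,\qquad 54\,\alpha_1+320\,\alpha_2=0 .
$$
If $\alpha_2\neq0$, then $\cE\cdot C_1=1120/3$. But $C_1$ lifts locally to $\Omega$ after a base change of degree at most $2$, so $\cE\cdot C_1\in\frac12\Z$. Hence $\alpha_1=\alpha_2=0$.

The function $\wp^*u$ is now pluriharmonic outside a subset of codimension $2$ in the projective space $P$. So it is constant, and so is $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By \eqref{eq:PsiF} and \eqref{eq:chi}, the product $\Psi_\Lambda(\cdot,2^9F_\Lambda)\otimes J^*\chi_{10}^8$ is a section of $(\cF^4\otimes\cL^{-6})^N$ with divisor
$$
(2^9+2^{19})\,\cD'+N\,\cD''=N\,\cD .
$$
By Theorem \ref{thm:main} and \eqref{eq:Koecher}, it is a constant multiple of $\Phi^N$. Taking squared norms and applying Theorem \ref{thm:tau} gives the formula.
\end{proof}

\section{Appendix: degrees of Heegner divisors}

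Let $K=\II\oplus\langle-20\rangle$, and let $\Omega_K$ be its period domain, of dimension $19$. For a divisor $Z$ on $\Omega_K$ that is invariant under a torsion-free arithmetic group $\Gamma'$, set
$$
\deg Z=\int_{Z/\Gamma'}\omega^{18}\Big/\int_{\Omega_K/\Gamma'}\omega^{19}.
$$
This number does not depend on $\Gamma'$, and it is non-negative for effective $Z$. The divisor of a meromorphic automorphic form of weight $k$ has degree $k$ \cite{BKn}. For $\gamma\in K^\vee$ and a positive $m\in-\gamma^2/2+\Z$, put
$$
Z(m,\gamma)=\frac12\sum_{x\in\gamma+K,\ x^2=-2m}H_x .
$$

\begin{lemma}\label{lem:Eis}
We have $\deg Z(m,\gamma)=c\,m^{19/2}(1+\epsilon)$, where $|\epsilon|<0.0011$ and
$$
c=\frac{(2\pi)^{21/2}}{2\sqrt{20}\,\Gamma(21/2)},\qquad 23.7<c<23.8 .
$$
\end{lemma}

\begin{proof}
By \cite[Th.\,I]{Ku} and \cite{BKn}, the number $-2\deg Z(m,\gamma)$ is the $(m,\gamma)$-coefficient of the Eisenstein series of weight $21/2$ with constant term $\mathbf e_0$. The formula for these coefficients \cite{BKs} gives $\deg Z(m,\gamma)=c\,m^{19/2}\,\mathfrak S$. Here $\mathfrak S$ is the product of the local densities, that is, the singular series
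$$
\mathfrak S=\sum_{n\geq1}n^{-21}\sum_{a\in(\Z/n)^\times}\ \sum_{x\in K/nK}\exp\Bigl(\frac{2\pi ia}{n}\Bigl(\frac{(x+\gamma)^2}{2}+m\Bigr)\Bigr).
$$
The innermost sum factors according to $K=\II\oplus\langle-20\rangle$. The factor of the even unimodular lattice $\II$ has absolute value $n^{10}$, and the other has absolute value at most $n$. Hence
\[
|\mathfrak S-1|\leq\sum_{n\geq2}\phi(n)\,n^{-10}=\zeta(9)/\zeta(10)-1<0.0011.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:degree}
Let $\lambda\in\one+\Lambda$ with $\lambda^2=-5$, and let $\kappa=\kappa_\lambda$. Then
$$
\deg\,(2\,\cD'_\kappa-\cD'-81\,\cD'')|_{H_\lambda}>6 .
$$
\end{proposition}

\begin{proof}
By Lemma \ref{lem:lat} (2), we may take $\lambda=(e+3f)/2$. Then $\Lambda\cap\lambda^\perp=\II\oplus\Z(3e-f)\cong K$.

For a root $d$, we have $\kappa(d)=1$ if and only if $\langle d,\lambda\rangle$ is even. Also $\kappa(d)=0$ for $d\in\Delta''$. Therefore
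\begin{equation}\label{eq:alt}
2\,\cD'_\kappa-\cD'-81\,\cD''=\frac12\sum_{d\in\Delta}(-1)^{\langle d,\lambda\rangle}H_d-80\,\cD''.
\end{equation}

Fix a class in $\Lambda^\vee/\Lambda$ and a value $j$ taken by $\langle\cdot,\lambda\rangle$ on that class. The vectors $x$ with these data form one coset of $K$. Their projections to $\lambda^\perp$ have norm $x^2+j^2/5$. For the zero class, every integer $j$ occurs. So the first term of \eqref{eq:alt} restricts on $H_\lambda$ to
$$
\sum_{|j|\leq3}(-1)^j\,Z(1-j^2/10,\gamma_j)
$$
for suitable $\gamma_j\in K^\vee$. We discard the effective terms with $j=\pm2$ and use $0.9^{19/2}+0.1^{19/2}<0.368$. By Lemma \ref{lem:Eis}, the degree is greater than
$$
23.7\,(0.9989-2\cdot1.0011\cdot0.368)>6.2 .
$$

The restriction of $\cD''$ comes from the two classes $e/2$, $f/2$ and the four values $j=\pm1/2,\pm3/2$. It is a sum of eight divisors $Z(m,\gamma)$ with $m<1/4$. Hence
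$$
80\deg\cD''|_{H_\lambda}<80\cdot8\cdot23.8\cdot1.0011\cdot2^{-19}<0.03 .
$$
Since $6.2-0.03>6$, the proposition follows.
\end{proof}

\end{document}
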